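\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tp}{\widetilde{\pi}}
\newcommand{\dd}{\mathrm{d}}

\title{Time-periodic behavior in interacting particle systems with finitely many states, finite range and positive rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider continuous-time interacting particle systems on~$\Z^d$ with finitely many states per site and translation-invariant rates of finite range. It has been an open question whether the law of such a system can oscillate forever: the known examples use either continuous spins or interactions of infinite range.

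The main result is an explicit example in every dimension~$d\geqslant3$, with strictly positive rates of range one. In the construction, we ask for rotation invariance only on a linear class of densities, and on such a class it can hold exactly for a finite set of spins. This produces a circle of ergodic Gibbs measures, along which the dynamics moves at constant speed.

We then study the stability of the oscillations and their lifetime in finite volume. We show that the mechanism cannot operate in dimension two, and we give an example with two states per site and strictly positive rates when~$d\geqslant4$.
\end{abstract}

\section{Introduction}

A basic question about large stochastic systems is whether local interactions can sustain a collective rhythm. A continuous-time Markov chain on a finite set always converges in law. For infinitely many interacting components, one can ask for a law which is periodic in time without being stationary, although the rates do not depend on time and each component is updated by its own Poisson clock.

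The standard framework for this question is that of interacting particle systems on~$\Z^d$~\cite{liggett}, with finitely many states per site and translation-invariant rates of finite range. In dimension one the answer is negative: Mountford~\cite{mountford} and Ram\'irez and Varadhan~\cite{rv} proved that every limit point of the law is stationary. Grinstein, Mukamel, Seidin and Bennett~\cite{gmsb} argued that oscillating phases should exist in dimension three and higher, and they are seen in simulations~\cite{wood}. A recent review~\cite{fv} describes this prediction as unproved.

Rigorous examples have so far required leaving this framework. Maes and Shlosman~\cite{ms} added a uniform rotation to a reversible dynamics of the ordered XY model, which has continuous spins. They conjectured a similar behavior for a driven clock model. Jahnel and K\"ulske~\cite{jk14}, building on~\cite{eko}, obtained an example with finitely many states for~$d\geqslant3$ by recording the arc of the circle in which each XY spin lies. This is the closest earlier result. Its rates have infinite range, because the coarse-grained field is no longer Markov. Jahnel and K\"oppl~\cite{jkper} gave examples in dimensions one and two, again with infinite range. In discrete time the situation is different, since the synchronous update provides a global clock; see for instance~\cite{cm}. To our knowledge, no example in continuous time with finitely many states and finite range was known, even with rates allowed to vanish. We refer to~\cite{jkper,swart} for discussions of the problem.

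The difficulty is that a periodic orbit is a circle of laws. In~\cite{ms,jk14} this circle comes from the rotations of a continuous spin, and a finite set of states has no continuous symmetry.

A comparable difficulty appears in the kinetic theory of alignment, where there are too few conservation laws to determine the motion along the manifold of equilibria. It is resolved by the generalized collisional invariants of Degond and Motsch~\cite{dm}. A linear form of this idea is given by Frouvelle~\cite[Section~3.3.2]{frouvelle}. The conservation identity is required only for densities satisfying a family of linear constraints. Equivalently, the adjoint equation has to be solved only modulo the span of these constraints.

Our construction resembles this principle in two ways. First, we ask a sum over finitely many spins to be invariant under rotations only for polynomial densities of bounded degree. A quadrature formula has this property, so a polynomial Boltzmann weight gives a finite-state model whose Gibbs measures can be rotated by any angle. Second, we ask the generator to act as this rotation only modulo the linear equations which define the Gibbs measures. This leaves enough freedom to make all the rates positive. The result is a particle system with a periodic orbit in every dimension~$d\geqslant3$.

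Two other ingredients have precedents. Polynomial weights are known to make some discrete and continuous spin models share their partition functions~\cite{dmns}. Our proof of long-range order uses the infrared method of Fr\"ohlich, Simon and Spencer~\cite{fss}, and the form of our weight was suggested by the use of this method for truncated models by Salmhofer and Seiler~\cite{ss}.

In Section~\ref{presentation}, we present the model and the main theorem, which is proved in Section~\ref{derivation}. In Section~\ref{properties}, we study attraction, finite volumes and the role of the dimension. In Section~\ref{two}, we reduce the number of states to two. Two estimates are proved in the appendix.

\section{A particle system with a rotating magnetization}
\label{presentation}

\subsection{Starting point: particle systems and Gibbs measures}

Let~$S$ be a finite set. For~$\sigma\in S^{\Z^d}$, we write~$\sigma^{x,a}$ for the configuration in which~$\sigma_x$ is replaced by~$a$. A function is local if it depends on finitely many sites. We consider generators
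\begin{equation}
\cL f(\sigma)=\sum_{x\in\Z^d}\sum_{a\in S}c_x(\sigma,a)\big(f(\sigma^{x,a})-f(\sigma)\big).
\label{generator}
\end{equation}
We call the system \emph{admissible} if the rates are translation-invariant, local, and strictly positive for all~$a\neq\sigma_x$. The closure of~$\cL$ then generates a Feller semigroup~$P_t$, and local functions form a core. A law~$\mu$ is stationary if and only if~$\mu(\cL f)=0$ for all local~$f$~\cite[Chapter~I]{liggett}. A \emph{periodic orbit} is a curve~$t\mapsto\mu P_t$ which is periodic and not constant.

We will use the following criterion. If a weakly continuous curve of laws satisfies
\begin{equation}
\tfrac{\dd}{\dd t}\mu_t(f)=\mu_t(\cL f)\quad\text{for all local }f,
\label{forward}
\end{equation}
then~$\mu_t=\mu_0P_t$. Indeed, the integrated form of~\eqref{forward} extends to the domain of the generator, so~$s\mapsto\mu_s(P_{t-s}f)$ has zero derivative.

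We also need some standard facts on Gibbs measures for a finite-range interaction without hard constraints~\cite[Theorems~1.33, 7.7, 14.15 and~14.17]{georgii}. A measure is Gibbs as soon as it has the prescribed one-site conditional laws. A Gibbs measure is extremal if and only if it is tail trivial. A translation-invariant Gibbs measure is ergodic if and only if it is extremal among the translation-invariant ones, and it is always a mixture of ergodic Gibbs measures.

\subsection{The model and the main result}

Let~$\gamma$ be the standard Gaussian measure on~$\C=\mathbb{R}^2$, so that~$\int|y|^2\,\dd\gamma=2$. Polynomials on~$\C$ are understood as polynomials in the real and imaginary parts. We fix integers~$k\geqslant1$ and~$n\geqslant2^dk+2$.

The Gauss--Hermite formula with~$n$ nodes has positive weights and is exact up to degree~$2n-1$. The product of two such formulas gives a set~$S\subset\C$ of~$n^2$ points and weights~$w(a)>0$ such that
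\begin{equation}
\sum_{a\in S}w(a)p(a)=\int p\,\dd\gamma\quad\text{for every polynomial~$p$ of degree at most }2^{d+1}k+2.
\label{quadrature}
\end{equation}
This set~$S$ is our state space. We put~$a_*=\max_{a\in S}|a|$.

A \emph{cube} is a translate of~$\{0,1\}^d$. For~$y\in\C^{\Z^d}$, a cube~$c$ and a finite set~$\Lambda$, we define
\begin{equation}
Y_c=\sum_{x\in c}y_x,\qquad W_\Lambda(y)=\prod_{c\cap\Lambda\neq\emptyset}\big(1+|Y_c|^2\big)^k.
\label{weight}
\end{equation}
Each site lies in~$2^d$ cubes, so~$W_\Lambda$ has degree at most~$2^{d+1}k$ in each variable. For~$a\in S^\Lambda$, let~$ay$ be the configuration equal to~$a$ in~$\Lambda$ and to~$y$ outside, and let~$w(a)=\prod_xw(a_x)$. We set
\begin{equation}
\pi_\Lambda f(y)=\frac1{Z_\Lambda(y)}\sum_{a\in S^\Lambda}w(a)W_\Lambda(ay)f(ay),
\label{kernel}
\end{equation}
where~$Z_\Lambda$ is chosen so that~$\pi_\Lambda1=1$. This makes sense for arbitrary complex values outside~$\Lambda$. When~$\Lambda=\{x\}$, we write~$W_x$,~$Z_x$ and~$\pi_x$. The set~$\cG$ of Gibbs measures consists of the laws~$\mu$ on~$S^{\Z^d}$ such that~$\mu\pi_\Lambda=\mu$ for all finite~$\Lambda$.

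Let~$R_x$ be the derivative at~$\varphi=0$ along the rotation~$y_x\mapsto e^{i\varphi}y_x$ of one spin, and let
\begin{equation}
s_x=-R_x\log W_x=2k\sum_{c\ni x}\frac{\operatorname{Im}(y_x\overline{Y_c})}{1+|Y_c|^2}.
\label{def_s}
\end{equation}
We have~$|s_x|\leqslant2^dk|y_x|$. For a frequency~$0<\omega\leqslant(2^{d+1}ka_*)^{-1}$, the rates of our model are
\begin{equation}
c_x(\sigma,a)=\frac{w(a)W_x(\sigma^{x,a})}{Z_x(\sigma)}\,\big(1+\omega\,s_x(\sigma^{x,a})\big).
\label{rates}
\end{equation}
This is the heat-bath dynamics, with a bias towards the values which are ahead of the neighboring spins in the counterclockwise direction. The last factor lies in~$[\frac12,\frac32]$, so the system is admissible. The rates at~$x$ depend only on the sites~$z$ with~$|z-x|_\infty\leqslant1$, and they are invariant under all symmetries of the lattice.

\begin{thm} Periodic behavior.
\label{main}

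Let~$d\geqslant3$ and~$k\geqslant9$, and consider the rates~\eqref{rates}.
\begin{itemize}
\item[(i)] Each~$P_t$ acts on~$\cG$ as an affine bijection, and every~$\mu\in\cG$ satisfies
\[
\mu P_{2\pi/\omega}=\mu,\qquad \mu P_t(\sigma_x)=e^{i\omega t}\mu(\sigma_x).
\]
\item[(ii)] There is a translation-invariant ergodic~$\mu\in\cG$ with~$|\mu(\sigma_0)|^2\geqslant\frac12$. The curve~$t\mapsto\mu P_t$ is a periodic orbit of minimal period~$2\pi/\omega$, made of ergodic Gibbs measures.
\end{itemize}
\end{thm}

By ergodicity, the oscillation is visible in a single realization: for each~$t$, the spatial average of the spins is almost surely~$e^{i\omega t}\mu(\sigma_0)$. The theorem also has a static consequence. The interaction~\eqref{weight} has finite range, finitely many states and no hard constraint, and it has uncountably many ergodic Gibbs measures. In~\cite{eko} this phenomenon was obtained with infinite range.

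\section{Derivation of the periodic orbit}
\label{derivation}

The proof has three steps. We describe the equilibria, we compute the motion along them, and we show that some of them are ordered. Only the last step uses~$d\geqslant3$ and~$k\geqslant9$.

\subsection{Step 1: equilibria}

Let~$\tp_\Lambda$ be the kernel obtained from~\eqref{kernel} by replacing the weighted sum by an integral against~$\gamma^{\otimes\Lambda}$. Applying~\eqref{quadrature} in each variable, we see that the two kernels have the same normalization:
\begin{equation}
Z_\Lambda(y)=\int W_\Lambda(uy)\,\gamma^{\otimes\Lambda}(\dd u)\quad\text{for all }y\in\C^{\Z^d}.
\label{sameZ}
\end{equation}
In particular~$Z_\Lambda(e^{i\varphi}y)=Z_\Lambda(y)$. We denote by~$\widetilde\cG$ the set of laws on~$\C^{\Z^d}$ which are invariant under all the~$\tp_\Lambda$, and we call this the Gaussian model.

\begin{prop} Structure of the Gibbs measures.
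\label{bijection}

The formulas
\[
\rho^\flat(f)=\rho(\pi_\Lambda f),\qquad\mu^\sharp(f)=\mu(\tp_\Lambda f),
\]
for bounded measurable~$f$ depending only on the sites of~$\Lambda$, define mutually inverse affine maps~$\flat:\widetilde\cG\to\cG$ and~$\sharp:\cG\to\widetilde\cG$. They commute with translations.
\end{prop}

\begin{proof}
If~$f$ depends only on~$\Lambda$ and~$\Lambda\subset\Lambda'$, we claim that
\begin{equation}
\pi_{\Lambda'}f=\tp_{\Lambda'}\pi_\Lambda f,\qquad\tp_{\Lambda'}f=\pi_{\Lambda'}\tp_\Lambda f.
\label{mixed}
\end{equation}
Both sides of the first identity are equal to
\[
\frac1{Z_{\Lambda'}(y)}\int\sum_{a\in S^\Lambda}w(a)f(a)W_{\Lambda'}(auy)\,\gamma^{\otimes\Lambda'\setminus\Lambda}(\dd u).
\]
For the left side, we apply~\eqref{quadrature} at the sites of~$\Lambda'\setminus\Lambda$, on which~$f$ does not depend. For the right side, we note that neither~$\pi_\Lambda f$ nor~$W_{\Lambda'}/W_\Lambda$ depends on the sites of~$\Lambda$. By~\eqref{sameZ}, integration over these sites gives a factor~$Z_\Lambda$, which cancels the denominator of~$\pi_\Lambda f$. The second identity is proved by exchanging the roles of sums and integrals.

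Let~$\rho\in\widetilde\cG$. By~\eqref{mixed}, the number~$\rho(\pi_\Lambda f)$ does not change when~$\Lambda$ is enlarged. Kolmogorov's theorem therefore defines a law~$\rho^\flat$ on~$S^{\Z^d}$. It belongs to~$\cG$, since~$\pi_\Lambda\pi_\Delta=\pi_\Lambda$ for~$\Delta\subset\Lambda$. The same argument applies to~$\mu^\sharp$. Finally, for~$\Lambda'$ large enough,
\[
(\rho^\flat)^\sharp(f)=\rho(\pi_{\Lambda'}\tp_\Lambda f)=\rho(\tp_{\Lambda'}f)=\rho(f),
\]
and likewise~$(\mu^\sharp)^\flat=\mu$.
\end{proof}

The Gaussian model is invariant under global rotations. For~$\mu=\rho^\flat$, let~$\rho_\varphi$ be the image of~$\rho$ under~$y\mapsto e^{i\varphi}y$, and define
\begin{equation}
\mu_\varphi=(\rho_\varphi)^\flat.
\label{action}
\end{equation}
This is a weakly continuous action of the circle on~$\cG$ by affine bijections commuting with translations. It therefore preserves extremality and ergodicity.

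\subsection{Step 2: generalized invariants}

A natural way to prove that a law oscillates would be to find an invariant of the form~$e^{-i\omega t}\psi(\sigma)$, that is, a continuous function~$\psi\neq0$ with~$P_t\psi=e^{i\omega t}\psi$. An admissible system has none. Indeed, the law at any positive time has full support, so starting from a maximum point of~$|\psi|$ we find that~$\psi$ is constant, hence zero.

As in~\cite{dm,frouvelle}, we weaken the requirement. We say that~$e^{-i\omega t}\psi$ is a \emph{generalized invariant} if~$\mu(\cL\psi-i\omega\psi)=0$ for all~$\mu\in\cG$. The class~$\cG$ is defined by the linear constraints~$\mu(\pi_xg-g)=0$. It is therefore enough that~$\cL\psi-i\omega\psi$ be a linear combination of functions~$\pi_xg-g$.

\begin{lemma}
\label{invariants}
At every point of~$\C^{\Z^d}$ we have
\begin{equation}
\pi_xs_x=0,\qquad\pi_xy_x=\tp_xy_x,\qquad\pi_x(s_xy_x)=i\,\pi_xy_x.
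\label{ward}
\end{equation}
The generator with rates~\eqref{rates} is
\begin{equation}
\cL f=\sum_x\big(\pi_xf-f+\omega\,\pi_x(s_xf)\big),
\label{Lform}
\end{equation}
and~$e^{-i\omega t}\sigma_x$ is a generalized invariant:
\begin{equation}
(\cL-i\omega)\sigma_x=(1+i\omega)(\pi_x\sigma_x-\sigma_x).
\label{gci}
\end{equation}
\end{lemma}

\begin{proof}
We have~$s_xW_x=-R_xW_x$, and~$R_x$ does not increase degrees. By~\eqref{quadrature}, the three sums in~\eqref{ward} can be replaced by Gaussian integrals. This gives the second identity. The other two follow from~$\int R_xp\,\dd\gamma=0$, applied to~$p=W_x$ and~$p=y_xW_x$, and from~$R_xy_x=iy_x$. The first identity shows that~$\sum_ac_x(\sigma,a)=1$, which gives~\eqref{Lform}. It also shows that the term of index~$x$ in~\eqref{Lform} vanishes when~$f$ does not depend on~$\sigma_x$. The third identity then gives~\eqref{gci}.
\end{proof}

It remains to show that the dynamics stays in the class on which the invariance holds.

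\begin{prop} Motion along the equilibria.
\label{motion}

For every~$\mu\in\cG$ and~$t\geqslant0$, we have~$\mu P_t=\mu_{\omega t}$.
\end{prop}

\begin{proof}
Write~$\mu=\rho^\flat$. Let~$f$ depend only on a finite set~$\Delta$, and let~$\Lambda$ contain all the cubes which meet~$\Delta$. By definition,
\[
\mu_\varphi(f)=\int\pi_\Lambda f(e^{i\varphi}y)\,\rho(\dd y).
\]
In this formula only the spins outside~$\Lambda$ are rotated. The denominator~$Z_\Lambda$ does not change, by~\eqref{sameZ}. Since~$W_\Lambda$ is invariant under global rotations, we have
\[
\sum_{x\notin\Lambda}R_xW_\Lambda=-\sum_{x\in\Lambda}R_xW_\Lambda=W_\Lambda\sum_{x\in\Lambda}s_x.
\]
Hence
\[
\tfrac{\dd}{\dd\varphi}\,\pi_\Lambda f(e^{i\varphi}y)=\sum_{x\in\Lambda}\pi_\Lambda(s_xf)(e^{i\varphi}y),
\]
and the right side is bounded uniformly in~$y$. If~$x\notin\Delta$, then~$\pi_\Lambda(s_xf)=\pi_\Lambda(f\,\pi_xs_x)=0$. Here we use that~\eqref{ward} holds even when some neighbors of~$x$ take values outside~$S$. If~$x\in\Delta$, then~$s_xf$ depends only on~$\Lambda$. Integrating against~$\rho$, we get
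\begin{equation}
\tfrac{\dd}{\dd\varphi}\,\mu_\varphi(f)=\sum_{x\in\Delta}\mu_\varphi(s_xf).
\label{tangent}
\end{equation}
On the other hand~$\mu_\varphi\in\cG$, so~\eqref{Lform} gives~$\mu_\varphi(\cL f)=\omega\sum_{x\in\Delta}\mu_\varphi(s_xf)$. The curve~$t\mapsto\mu_{\omega t}$ thus satisfies~\eqref{forward}.
\end{proof}

By~\eqref{gci}, we now have~$\frac{\dd}{\dd t}\mu P_t(\sigma_x)=i\omega\,\mu P_t(\sigma_x)$ for~$\mu\in\cG$. This completes the proof of Theorem~\ref{main}(i).

\subsection{Step 3: existence of ordered equilibria}

Consider the torus~$(\Z/L\Z)^d$, with~$L\geqslant4$ even and~$N=L^d$ sites. Let~$W$ be the product of~$(1+|Y_c|^2)^k$ over its~$N$ cubes, and let~$Z=\int W\,\dd\gamma^{\otimes N}$. We write~$\E_L$ for the expectation under~$Z^{-1}W\gamma^{\otimes N}$, and~$M=N^{-1}\sum_xy_x$.

\begin{prop} Long-range order.
\label{order}

If~$d\geqslant3$ and~$k\geqslant9$, then~$\liminf_{L\to\infty}\E_L|M|^2\geqslant\frac35$.
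\end{prop}

\begin{proof}
The infrared bound, proved in Lemma~\ref{infrared} of Appendix~\ref{app_infrared}, gives
\[
\E_L|M|^2\geqslant\E_L|y_0|^2-6-o(1).
\]
To estimate~$\E_L|y_0|^2$, we bound~$Z$ from both sides. We translate all spins by the real number~$b=\sqrt{2k}$ and use Jensen's inequality:
\[
\log Z=\log\int W(y+b)\,e^{-b\sum_x\operatorname{Re}y_x-Nb^2/2}\,\dd\gamma^{\otimes N}\geqslant\int\log W(y+b)\,\dd\gamma^{\otimes N}-Nk.
\]
The function~$\log(1+|z|^2)$ is subharmonic on~$\C$, and the law of~$Y_c$ under~$\gamma^{\otimes N}$ is radial. Therefore
\begin{equation}
N^{-1}\log Z\geqslant k\log(1+2k\,4^d)-k.
\label{lowerZ}
\end{equation}
Next,~$\E_L\log W-\log Z$ is a relative entropy, so it is nonnegative. By concavity and~$\E_L|Y_c|^2\leqslant4^d\E_L|y_0|^2$, we obtain
\[
N^{-1}\log Z\leqslant k\log\big(1+4^d\,\E_L|y_0|^2\big).
\]
Together these give~$\E_L|y_0|^2\geqslant2k/e-4^{-d}>6.6$.
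\end{proof}

We now pass to infinite volume. The function~$\log W$ is~$2^dk$-Lipschitz in each spin. The conditional density of a spin with respect to~$\gamma$ is therefore at most~$Ce^{2^dk|y_x|}$, whatever the other spins. So the torus measures are tight and~$|y_x|^2$ is uniformly integrable. Let~$\rho$ be a limit point. It is translation-invariant, and it belongs to~$\widetilde\cG$ because the kernels~$\tp_\Lambda$ preserve bounded continuous local functions.

Let~$M_B$ be the average of the spins in a box~$B$. On the torus,~$M$ is the average of the translates of~$M_B$, so~$\E_L|M_B|^2\geqslant\E_L|M|^2$. Thus~$\rho(|M_B|^2)\geqslant\frac35$ for every~$B$. By the ergodic theorem, some ergodic component~$\rho'\in\widetilde\cG$ of~$\rho$ satisfies~$|\rho'(y_0)|^2\geqslant\frac12$.

The measure~$\mu=(\rho')^\flat$ is ergodic by Proposition~\ref{bijection}, and~\eqref{ward} gives
\[
\mu(\sigma_0)=\rho'(\pi_0y_0)=\rho'(\tp_0y_0)=\rho'(y_0).
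\]
Since~$\mu P_t(\sigma_0)=e^{i\omega t}\mu(\sigma_0)\neq0$, the minimal period is~$2\pi/\omega$. This ends the proof of Theorem~\ref{main}.

\section{Properties of the model}
\label{properties}

We will use the following attractor property. It comes from the free energy method of Holley~\cite{holley}, extended to non-reversible systems in~\cite{kunsch,jk19}. A proof is included in Appendix~\ref{app_entropy}.

\begin{lemma}
\label{attractor}
Suppose that an admissible system has a stationary measure which is Gibbs for a translation-invariant interaction of finite range without hard constraints. Then, for every translation-invariant law~$\nu$, all limit points of~$\nu P_t$ as~$t\to\infty$ are Gibbs for this interaction.
\end{lemma}

\subsection{Stability of the oscillations}

\begin{thm} Attraction and finite volume.
\label{stability}

Under the assumptions of Theorem~\ref{main}, let~$T=2\pi/\omega$.
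\begin{itemize}
\item[(i)] If~$\nu$ is translation-invariant, every limit point of~$\nu P_t$ belongs to~$\cG$, and so is fixed by~$P_T$.
\item[(ii)] If~$\mu$ is extremal in~$\cG$ and~$\nu$ is a law with~$\nu\ll\mu$, then~$\nu P_t(g)-\mu P_t(g)\to0$ for every local~$g$. There is such a~$\mu$ with~$|\mu(\sigma_0)|^2\geqslant\frac12$.
\item[(iii)] On the torus with~$N=L^d$ sites, the law~$\mu^L(\sigma)=Z^{-1}w(\sigma)W(\sigma)$ is stationary. For large even~$L$ and all~$t\geqslant0$, the magnetization~$M=N^{-1}\sum_x\sigma_x$ satisfies, in~$L^2(\mu^L)$,
\[
\|M\|^2\geqslant\frac12,\qquad\|P_tM-e^{i\omega t}M\|^2\leqslant(1+\omega^2)\,a_*^2\,\frac tN.
\]
\end{itemize}
\end{thm}

The last point shows that a finite system keeps its phase for a time at least proportional to its volume.

\begin{proof}
The average of an orbit in~$\cG$ over one period is a stationary Gibbs measure. So~(i) follows from Lemma~\ref{attractor}.

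For~(ii), let~$g$ be real and local, and set~$\Gamma(h)=\sum_{x,a}c_x(\sigma,a)(h(\sigma^{x,a})-h(\sigma))^2$. For the process started from~$\mu$, the martingale~$s\mapsto P_{t-s}g(\sigma(s))$ is bounded by~$\|g\|_\infty$. Computing its variance gives
\[
\int_0^t\mu_{\omega s}\big(\Gamma(P_{t-s}g)\big)\,\dd s\leqslant\|g\|_\infty^2.
\]
Fix~$\theta\in[0,T]$ and let~$t_j=\theta+jT$. We apply this bound with~$t=t_J$, use periodicity and let~$J\to\infty$. We get
\[
\sum_{j\geqslant1}\int_0^T\mu_{\omega s}\big(\Gamma(P_{t_j-s}g)\big)\,\dd s<\infty.
\]
There is thus~$s\in[0,T]$ such that the functions~$g_j=P_{t_j-s}g$ satisfy~$\mu_{\omega s}(\Gamma(g_j))\to0$.

Let~$h$ be a weak-$*$ limit point of~$(g_j)$ in~$L^\infty(\mu_{\omega s})$. The rates are bounded below, and composition with~$\sigma\mapsto\sigma^{x,a}$ is bounded on~$L^2(\mu_{\omega s})$. Hence~$h(\sigma^{x,a})=h(\sigma)$ almost surely for all~$x$ and~$a$. So~$h$ is almost surely equal to a tail function, and it is constant since~$\mu_{\omega s}$ is extremal. The constant is~$\mu_{\omega s}(g_j)=\mu_{\omega\theta}(g)$. As~$\nu P_s\ll\mu_{\omega s}$, we conclude that
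\[
\nu P_{t_j}(g)=\nu P_s(g_j)\longrightarrow\mu_{\omega\theta}(g).
\]
The convergence is uniform in~$\theta$, because both sides are~$\|\cL g\|_\infty$-Lipschitz in~$\theta$. Finally, the continuous convex function~$\mu\mapsto|\mu(\sigma_0)|^2$ attains its maximum on the compact set~$\cG$ at an extreme point.

For~(iii), we have~$\sum_xs_x=0$ on the torus by rotation invariance of~$W$. So~\eqref{Lform} gives~$\mu^L(\cL f)=0$ for all~$f$. By~\eqref{quadrature} we have~$\|M\|^2=\E_L|M|^2$, and Proposition~\ref{order} applies.

Let~$\mathcal E(u)=\sum_x\|u-\pi_xu\|^2$. Our rates are at least half the heat-bath rates and~$\mu^L$ is stationary, so~$2\operatorname{Re}\langle u,\cL u\rangle\leqslant-\mathcal E(u)$. By~\eqref{gci}, the function~$u_t=e^{-i\omega t}P_tM-M$ solves
\[
\partial_tu_t=(\cL-i\omega)u_t+(1+i\omega)\sum_x(\pi_xM-M),\qquad u_0=0.
\]
Each~$\pi_x$ is an orthogonal projection. Therefore
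\[
\tfrac{\dd}{\dd t}\|u_t\|^2\leqslant-\mathcal E(u_t)+2|1+i\omega|\sqrt{\mathcal E(u_t)\mathcal E(M)}\leqslant(1+\omega^2)\,\mathcal E(M),
\]
and we conclude with~$\mathcal E(M)\leqslant a_*^2/N$.
\end{proof}

\subsection{Influence of the dimension}

In dimension two, periodic orbits are known to be impossible for reversible systems~\cite{jkrev} and for systems with a stationary product measure~\cite{koppl}, under non-degeneracy assumptions. Those results also cover orbits which are not translation-invariant. The next theorem allows non-reversible rates and an arbitrary finite-range Gibbs stationary measure. It shows that~$d\geqslant3$ is sharp for examples of our kind. The proof adapts the argument of Mermin~\cite{mermin}.

\begin{thm} Dimension two.
\label{dimtwo}

Under the assumptions of Lemma~\ref{attractor}, suppose that~$d\leqslant2$. Then every Gibbs measure of the interaction is stationary. In particular, no periodic orbit contains a Gibbs measure or a translation-invariant law.
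\end{thm}

\begin{proof}
Let~$\mu$ be the stationary Gibbs measure. We write~$\pi_x$ for the one-site kernels of the interaction and~$\pi_x(a|\sigma)$ for the corresponding probabilities. Let~$\cL_x$ be the term of index~$x$ in~\eqref{generator}, and set
\[
q_x(\sigma)=\sum_{a\neq\sigma_x}\Big(c_x(\sigma^{x,a},\sigma_x)\frac{\pi_x(a|\sigma)}{\pi_x(\sigma_x|\sigma)}-c_x(\sigma,a)\Big).
\]
Then~$\pi_x(\cL_xf)=\pi_x(q_xf)$ for all~$f$, and in particular~$\pi_xq_x=0$. Choose~$r$ such that~$q_x$ depends only on the sites within distance~$r$ of~$x$.

We first show that~$B_z=\sum_{|x-z|\leqslant r}q_x$ does not depend on~$\sigma_z$. Let~$f=B_z-\pi_zB_z$. For~$|x-z|>r$ we have~$\mu(q_xf)=\mu(q_x\,\pi_zf)=0$. Stationarity then gives
\[
0=\mu(\cL f)=\sum_x\mu(q_xf)=\mu(B_zf)=\mu(f^2).
\]
Since~$\mu$ has full support,~$f$ vanishes identically.

Now let~$\nu$ be any Gibbs measure, and let~$K_{xz}=\nu(q_xq_z)$. This symmetric matrix has bounded entries and vanishes for~$|x-z|>r$. Moreover~$\sum_xK_{xz}=\nu(B_z\,\pi_zq_z)=0$. For every finitely supported real function~$\chi$, it follows that
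\[
\nu\Big(\big(\textstyle\sum_x\chi_xq_x\big)^2\Big)=-\frac12\displaystyle\sum_{x,z}K_{xz}(\chi_x-\chi_z)^2\leqslant C\sum_{|x-z|\leqslant r}(\chi_x-\chi_z)^2.
\]
If~$g$ is local and~$\chi=1$ on the sites on which~$g$ depends, then~$\nu(\cL g)=\nu(g\sum_x\chi_xq_x)$. By recurrence in dimension~$d\leqslant2$, the right side of the last display can be made arbitrarily small among such~$\chi$. Hence~$\nu(\cL g)=0$, and~$\nu$ is stationary.

Finally, a translation-invariant law on a periodic orbit is a limit point of its own trajectory, so it is Gibbs by Lemma~\ref{attractor}.
\end{proof}

\section{Reduction to two states}
\label{two}

We now turn to spin systems in the sense of~\cite[Chapter~III]{liggett}, which have two states per site.

\begin{thm} Spin systems.
\label{binary}

For every~$d\geqslant4$, there is an admissible system on~$\{0,1\}^{\Z^d}$ with a periodic orbit of translation-invariant laws.
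\end{thm}

It is enough to treat~$d=4$, since we can then place independent copies on parallel sublattices. We use the fourth direction to write the spins of the three-dimensional model in binary. Because the rates must be positive and translation-invariant, the positions of the binary words cannot be fixed in advance. They will be part of the Gibbs measure.

\subsection{The binary interaction}

Let~$k$ be large, and let~$S$ be the set of~\eqref{quadrature} for~$d=3$, where~$n=2^r$ is the smallest power of two with~$n\geqslant8k+2$. We identify~$S$ with~$\{0,1\}^{2r}$ and encode~$a\in S$ by the word
\[
1\,1\,0\;a_1\,0\;a_2\,0\,\cdots\,a_{2r}\,0,\qquad\text{of length }\ell=4r+3=O(\log k).
\]
For~$v=(x,j)\in\Z^3\times\Z$, let~$B_v=\{x\}\times\{j,\dots,j+\ell-1\}$. The site~$v$ is \emph{marked} in~$\eta\in\{0,1\}^{\Z^4}$ if~$\eta$ restricted to~$B_v$ is one of these words. We then denote by~$\sigma_v\in S$ the encoded spin.

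Two words cannot overlap, since each ends with~$0$ and contains~$11$ only at its beginning. Consequently, changing the spin encoded at a marked site changes neither the set of marked sites nor the other spins.

For a cube~$c\subset\Z^3$, we say that~$(c,j)$ is \emph{full} if all the sites of~$c\times\{j\}$ are marked. We consider the Gibbs measures for the formal weight
\begin{equation}
W\prod_{v\text{ marked}}|S|\,w(\sigma_v),\qquad W=\prod_{(c,j)\text{ full}}\Big(1+\Big|\sum_{x\in c}\sigma_{(x,j)}\Big|^2\Big)^k.
\label{binweight}
\end{equation}
This is a translation-invariant interaction of finite range, without hard constraints. We still write~$\pi_\Lambda$ for its kernels. We set~$s_v=-R_v\log W$ if~$v$ is marked, and~$s_v=0$ otherwise. This is a local function of~$\eta$. In the sum defining~$\pi_{B_v}s_v$, only the words contribute, so the proof of~\eqref{ward} gives
\begin{equation}
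\pi_{B_v}s_v=0.
\label{binward}
\end{equation}

\begin{prop} A circle of binary Gibbs measures.
\label{bincircle}

For~$k$ large enough, there are~$m>0$ and a weakly continuous~$2\pi$-periodic family~$(\mu_\varphi)$ of translation-invariant Gibbs measures for~\eqref{binweight} such that, for all local~$f$,
\begin{equation}
\tfrac{\dd}{\dd\varphi}\mu_\varphi(f)=\sum_v\mu_\varphi(s_vf),\qquad\mu_\varphi\big(\mathbf 1_{\{0\text{ marked}\}}\,\sigma_0\big)=m\,e^{i\varphi}.
\label{bintangent}
\end{equation}
By~\eqref{binward}, the sum has finitely many nonzero terms.
\end{prop}

\begin{proof}
We work on~$(\Z/L\Z)^4$, where~$L$ is a large multiple of~$2\ell$, and we put~$N=L^3$. Let~$\zeta$ be obtained from~$\eta$ by setting to zero the digits~$a_1,\dots,a_{2r}$ of every word. Let~$\lambda$ be the law of~$\zeta$ when~$\eta$ is uniform. Under~$\lambda$, the columns~$\zeta_{(x,\cdot)}$ are independent and identically distributed.

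The configuration~$\eta$ is determined by~$\zeta$ and the spins at the marked sites. In these variables, the Gibbs measure of the torus is
\[
\mu^L=Z^{-1}\lambda(\zeta)\,W\prod_{v\text{ marked}}w(\sigma_v).
\]
Its Gaussian version is~$Z^{-1}\lambda(\zeta)W\prod_v\gamma(\dd y_v)$, with expectation~$\E_L$. Here we have added a variable~$y_v$ at each unmarked site, on which~$W$ does not depend. In both versions, let~$M_j$ be the sum of the spins at the marked sites of the layer~$j$, divided by~$N$.

\emph{Order in each layer.} We bound~$Z$ from below by keeping only the~$\zeta$ whose marked sites are exactly the layers~$j\in\ell\Z$. It has~$\lambda(\zeta)\geqslant2^{-L^4}$, and it gives~$L/\ell$ independent copies of the three-dimensional model. By~\eqref{lowerZ},
\[
L^{-4}\log Z\geqslant-\log2+\tfrac k\ell\big(\log(1+128k)-1\big).
\]
Since words do not overlap, the probability~$p$ that a given~$(c,j)$ is full is at most~$1/\ell$. For~$A\geqslant0$, the function~$p\mapsto p\log(1+A/p)$ is nondecreasing. Jensen's inequality, conditionally on~$(c,j)$ being full, then gives
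\[
L^{-4}\log Z\leqslant L^{-4}\,\E_L\log W\leqslant\tfrac k\ell\log\big(1+64\,\ell\,\E_L|y_0|^2\big).
\]
It follows that
\[
\E_L|y_0|^2\geqslant\frac{2k}{e\,\ell\,2^{\ell/k}}-\frac1{64\ell}.
\]
We fix~$k$ so that the right side is at least~$7$. We apply Lemma~\ref{infrared} with the columns of~$\zeta$ as labels. Given~$\zeta$ and the marked spins, the unmarked variables are independent centered Gaussians. They contribute at most~$2/N$ to the mean square of the average over a layer. Therefore~$\liminf_L\E_L|M_0|^2\geqslant1$.

\emph{Choice of a direction.} We define~$\mu^L_\varphi=G_\varphi\,\mu^L$, where
\[
G_\varphi=\prod_j\Big(1+\frac{\operatorname{Re}(e^{-i\varphi}M_j)}{2a_*}\Big).
\]
On discrete spins each factor lies in~$[\frac12,\frac32]$. The polynomial~$G_\varphi$ has degree at most one in each spin. By~\eqref{quadrature}, the mass of~$\mu^L_\varphi$ and its magnetization can be computed in the Gaussian version, which is invariant under the rotation of each layer separately. Averaging over these rotations, we find that~$\mu^L_\varphi$ has mass one and that
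\[
\mu^L_\varphi(M_0)=\frac{e^{i\varphi}}{4a_*}\,\E_L|M_0|^2.
\]
The law~$\mu^L_\varphi$ is invariant under translations in all four directions.

For fixed~$\zeta$, the polynomial~$V=WG_\varphi$ satisfies~$\partial_\varphi V=-\sum_vR_vV$. Let~$f$ be a local function of~$\eta$, and let~$\Delta$ be the finite set of~$v$ such that~$f$ depends on some site of~$B_v$. For marked~$v\notin\Delta$, the weighted sum of~$fR_vV$ over~$\sigma_v$ vanishes by~\eqref{quadrature}. For marked~$v\in\Delta$, we have~$-R_v\log V=s_v+O(1/N)$. Hence
\[
\tfrac{\dd}{\dd\varphi}\mu^L_\varphi(f)=\sum_{v\in\Delta}\mu^L_\varphi(s_vf)+O(1/N).
\]
By the Arzel\`a--Ascoli theorem and a diagonal argument,~$\mu^L_\varphi(f)$ converges along a subsequence, uniformly in~$\varphi$, for every local~$f$. The limits~$\mu_\varphi$ are Gibbs measures, because flipping one bit changes~$\log G_\varphi$ by~$O(1/N)$. They satisfy~\eqref{bintangent} with~$m\geqslant1/(4a_*)$.
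\end{proof}

\subsection{The flip rates}

We have to realize~\eqref{bintangent} with flips of one bit, again modulo the Gibbs constraints. We write~$\nabla_uf$ for the change in~$f$ when the bit at~$u$ is flipped.

Fix the configuration outside~$B_0$, and let~$p(\xi)>0$ be the conditional probability of~$\xi\in\{0,1\}^{B_0}$. By~\eqref{binward}, the vector~$p\,s_0$ is orthogonal to the constants. These form the kernel of the map~$f\mapsto(\nabla_uf)_{u\in B_0}$, so~$p\,s_0$ lies in the range of its adjoint. There are thus numbers~$J_u(\xi)$ such that
\[
\sum_\xi p(\xi)s_0(\xi)f(\xi)=\sum_\xi\sum_{u\in B_0}J_u(\xi)\nabla_uf(\xi)\quad\text{for all }f.
\]
The functions~$p$ and~$s_0$ depend on finitely many outside bits, and we choose~$J_u$ to depend only on those bits. Then~$j_{0,u}=J_u/p$ is a local function. By translation we obtain local functions~$j_{v,u}$, for~$u\in B_v$, such that
\[
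\pi_{B_v}(s_vf)=\pi_{B_v}\Big(\sum_{u\in B_v}j_{v,u}\nabla_uf\Big).
\]
We define
\[
\cL f=\sum_u(\pi_uf-f)+\omega\sum_v\sum_{u\in B_v}j_{v,u}\nabla_uf.
\]
The heat-bath rates are bounded below, so this system is admissible for small~$\omega>0$. Every Gibbs measure~$\mu$ satisfies~$\mu(\cL f)=\omega\sum_v\mu(s_vf)$. By Proposition~\ref{bincircle} and~\eqref{forward}, the curve~$t\mapsto\mu_{\omega t}$ is a periodic orbit of minimal period~$2\pi/\omega$. This proves Theorem~\ref{binary}.

\section{Conclusion}

We have seen that finitely many states, finite range and strictly positive rates are compatible with permanent oscillations in dimension three and higher, and that two states are enough from dimension four. The conclusion of the theorem of Mountford and Ram\'irez--Varadhan therefore fails for every~$d\geqslant3$. The construction rests on an invariance which holds only on a restricted class of densities, together with rates which preserve the corresponding Gibbs measures.

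Several questions remain. Our rates satisfy exact algebraic relations, and we do not prove that the oscillations survive a general small change of the rates. In particular, we do not settle the conjecture of~\cite{ms} for the specific clock model considered there. We do not classify the Gibbs measures, and so we make no claim of uniqueness for the stationary measure. The case of two states with positive rates in dimension three is not covered. Neither is the general case in dimension two, where Theorem~\ref{dimtwo} shows that a different mechanism would be needed.

\appendix
\section{Proofs of two estimates}

\subsection{The infrared bound}
\label{app_infrared}

We state the bound in a form which covers both models. In Section~\ref{derivation} there is only one label and~$J=1$. In Section~\ref{two} the labels are the columns of~$\zeta$, and~$J=L$ is the number of layers.

\begin{lemma}
\label{infrared}
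Let~$d\geqslant3$, let~$L\geqslant4$ be even, and let~$N=L^d$. Suppose that each site of~$(\Z/L\Z)^d$ carries a label~$\zeta_x$ in a finite set and a vector~$y_x\in\C^J$. Under the reference measure, all these variables are independent, the labels have a common law, and the vectors are standard Gaussian. Let~$\E$ be the expectation for the law with density proportional to
\[
W=\prod_cF\Big((\zeta_x)_{x\in c},\sum_{x\in c}y_x\Big),
\]
where~$F$ is symmetric in the labels and is a positive polynomial in its last argument. Then, for every component~$j$,
\[
\E|y_{0,j}|^2-\E\Big|\frac1N\sum_xy_{x,j}\Big|^2\leqslant\frac{2d}{d-2}+o(1)\quad\text{as }L\to\infty,
\]
where the error depends only on~$L$ and~$d$.
\end{lemma}

\begin{proof}
We cut the torus into slices~$\{x_1=l\}$, with configurations~$(\zeta^l,y^l)$. Each cube lies between two consecutive slices, so
\[
W=\prod_{l\in\Z/L\Z}K(\zeta^l,\zeta^{l+1},y^l+y^{l+1}),
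\]
where~$K$ is symmetric in its first two arguments and polynomial in the third. Let~$g$ be the Gaussian density on a slice. The kernel
\[
A(\zeta,u;\zeta',u')=\sqrt{g(u)}\;K(\zeta,\zeta',u+u')\,\sqrt{g(u')}
\]
defines a self-adjoint Hilbert--Schmidt operator on~$L^2$ of the law of the labels times Lebesgue measure. The partition function is~$Z=\operatorname{Tr}A^L$.

For a deterministic field~$h$ with values in~$\C^J$, let~$I(h)$ be the integral over all slices of
\[
\prod_lA(\zeta^l,y^l+h^l;\zeta^{l+1},y^{l+1}-h^{l+1}).
\]
Translations are unitary, so~$I(h)$ is the trace of a product of~$L$ operators with the same singular values as~$A$. H\"older's inequality for Schatten norms gives~$I(h)\leqslant\operatorname{Tr}|A|^L=Z$, since~$L$ is even.

Suppose that a second field~$b$ satisfies
\begin{equation}
b^l+b^{l+1}=h^l-h^{l+1}\quad\text{for all }l.
\label{bh}
\end{equation}
We have~$\sqrt{g(u+h^l)g(u-h^l)}=g(u)e^{-|h^l|^2/2}$. Writing~$\E_0$ for the reference expectation and~$\langle\cdot,\cdot\rangle$ for the real scalar product, we get
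\[
I(h)=e^{-|h|^2/2}\,\E_0W(\zeta,y+b)=e^{-(|h|^2+|b|^2)/2}\,Z\,\E e^{\langle b,y\rangle}.
\]
Thus~$\E e^{\langle b,y\rangle}\leqslant e^{(|h|^2+|b|^2)/2}$. Multiplying~$(b,h)$ by a small real number and expanding to second order, we obtain
\begin{equation}
\E\langle b,y\rangle^2\leqslant|b|^2+|h|^2.
\label{domination}
\end{equation}

Let~$p\in(-\pi,\pi]^d$ be a frequency of the torus with~$p_1\neq0$. The pair
\[
b_x=e^{ip\cdot x},\qquad h_x=\frac{1+e^{ip_1}}{1-e^{ip_1}}\,e^{ip\cdot x}
\]
satisfies~\eqref{bh}, and so do its real and imaginary parts. We apply~\eqref{domination} to these two real pairs, in each of the two real directions of the component~$j$, and we add the results:
\[
\widehat C(p):=\sum_x\cos(p\cdot x)\,\E\operatorname{Re}(y_{0,j}\overline{y_{x,j}})\leqslant2\Big(1+\cot^2\frac{p_1}2\Big)=\frac2{\sin^2(p_1/2)}.
\]
The same holds in the other lattice directions, so~$\widehat C(p)\leqslant2\pi^2/|p|_\infty^2$ for~$p\neq0$. By Fourier inversion, the left side of the inequality in the lemma is~$N^{-1}\sum_{p\neq0}\widehat C(p)$. For~$d\geqslant3$, the Riemann sums~$N^{-1}\sum_{p\neq0}2\pi^2/|p|_\infty^2$ converge to
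\[
2d\int_0^1u^{d-3}\,\dd u=\frac{2d}{d-2}.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{attractor}}
\label{app_entropy}

Let~$\mu$ be the stationary Gibbs measure, let~$\nu_t=\nu P_t$, and let~$\Lambda$ be a large cubic box. We denote by~$f$ the density of~$\nu_t$ with respect to~$\mu$ on the spins of~$\Lambda$. It is positive for~$t>0$. The relative entropy~$H(t)=\nu_t(\log f)$ lies in~$[0,C|\Lambda|]$, because the one-site conditional probabilities of~$\mu$ are bounded below.

Set~$u_{x,a}=\log(f(\sigma^{x,a})/f(\sigma))$, and let~$\bar c_x$ be the conditional expectation of~$c_x$ under~$\mu$ given the spins in~$\Lambda$. Since~$\mu(\cL f)=0$,
\[
H'(t)=\nu_t(\cL\log f)-\mu(\cL f)=\sum_{x\in\Lambda}\sum_a\nu_t\big(c_x(\cdot,a)\,u_{x,a}-\bar c_x(\cdot,a)(e^{u_{x,a}}-1)\big).
\]
Away from a boundary layer of bounded width,~$\bar c_x=c_x$. In this layer each term is bounded above by a constant, since for~$a\neq\sigma_x$ both rates lie in a compact subset of~$(0,\infty)$. With~$\Psi(u)=e^u-1-u$ and~$I_x=\sum_a\nu_t(\Psi(u_{x,a}))$, we get
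\begin{equation}
H'(t)\leqslant-c\sum_{x\text{ interior}}I_x+C|\partial\Lambda|,\qquad c>0.
\label{entropy}
\end{equation}

Let~$g$ be local, let~$g_x$ be its translate by~$x$, and set~$\delta(t)=|\nu_t(g-\pi_0g)|$. If~$x\in\Lambda$ is far enough from the boundary, translation invariance of~$\nu_t$ and self-adjointness of~$\pi_x$ in~$L^2(\mu)$ give
\[
\delta(t)=\big|\mu\big((f-\pi_xf)g_x\big)\big|\leqslant\|g\|_\infty\sum_a\nu_t\big(|e^{u_{x,a}}-1|\big)\leqslant C(\sqrt{I_x}+I_x).
\]
The last step uses~$|e^u-1|\leqslant C(\sqrt{\Psi(u)}+\Psi(u))$. Since~$\delta$ is bounded, this implies~$\delta(t)^2\leqslant CI_x$.

We insert this in~\eqref{entropy}, integrate over a bounded time interval, divide by~$|\Lambda|$ and let~$\Lambda$ increase to~$\Z^d$. The resulting bound does not depend on the interval, so~$\int_0^\infty\delta(t)^2\,\dd t<\infty$. The function~$\delta$ is Lipschitz, hence it tends to zero. Every limit point of~$\nu_t$ is therefore invariant under all the~$\pi_x$, and is a Gibbs measure.\qed

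\end{document}
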